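\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Id}{{\rm Id}}

\begin{document}

\title{Rotating Non-Kerr Black Holes in Quadratic Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stationary vacuum black holes for the Einstein-Hilbert action supplemented by terms quadratic in the curvature. We prove that, for every subextremal value of the spin, a curve of asymptotically flat black holes with nonzero Ricci tensor branches off the Kerr family.

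The proof also shows that every subextremal Kerr metric has a stationary negative mode of the Lichnerowicz operator.
\\

\noindent{\sc Key Words.} Quadratic Gravity, Kerr Metric, Lichnerowicz Operator, Bifurcation.

\noindent{\sc MSC Classification (2020).} 83C57, 83D05, 58J55.
\end{abstract}

\maketitle

\section{Introduction}

We consider rotating black holes in \emph{quadratic gravity}, the four-dimensional theory with Lagrangian $R-\alpha\langle C,C\rangle+\beta R^2$, where $R$ is the scalar curvature, $C$ is the Weyl tensor and $\alpha>0$. The case $\beta=0$ is called Einstein-Weyl gravity.

This theory has been studied intensively since Stelle showed that it is renormalizable, \cite{St}. Its field equations have order four, and every Ricci flat metric solves them. In general relativity, the theorems of Carter and Robinson (\cite{Ca}, \cite{Ro}) single out the Kerr metrics among stationary, axially symmetric black holes. A basic question about quadratic gravity is whether it has any others.

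For static, spherically symmetric metrics the answer is known. L\"u, Perkins, Pope and Stelle found a non-Schwarzschild branch numerically and asked for an existence proof, \cite{LPPS}. They later related this branch to the negative mode of Gross, Perry and Yaffe (\cite{LPPS2}, \cite{GPY}). Its expansion at the horizon is given to all orders in \cite{PSPP}. Recently, Goldstein and Jejjala gave a computer assisted existence proof for horizon radii near one particular value, \cite{GJ}. These constructions rely on a reduction to ordinary differential equations. With rotation, such a reduction is available for the near-horizon extreme geometries studied by Giacchini and Kol\'a\v{r} (\cite{GK}), but these are not asymptotically flat. As far as we know, the existence of a non-Kerr black hole has not been proved for any nonzero spin.

In this paper we prove existence in the whole subextremal range. For every $\alpha>0$, every $\beta$ and every $\chi\in(-1,1)$, we show that some Kerr metric with dimensionless spin $J/M^2=\chi$ is the endpoint of a curve of regular, asymptotically flat black holes satisfying
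$$R=0\,,\qquad \Ric=4\alpha B\not\equiv 0\,,$$
where $B$ is the Bach tensor. This is Theorem \ref{main}. No smallness of the spin is assumed and no numerical computation is used.

Branching requires a negative eigenvalue of the Lichnerowicz operator of Kerr. Such an eigenvalue was found numerically by Monteiro, Perry and Santos, \cite{MPS}. It marks the threshold of the Gregory-Laflamme instability (\cite{GL}) of the Kerr black string. Related rigorous results are the growing modes of the Schwarzschild string \cite{Co}, the perturbations of negative canonical energy in \cite{HW}, and the negative modes of the Riemannian Kerr metrics, whose rotation parameter is imaginary, \cite{BO}. For real rotation the operator is symmetric only with respect to an indefinite form, so a test tensor does not produce an eigenvalue.

To get around this, we count eigenvalues modulo two. The count is odd for Schwarzschild, and it can only change at a zero mode which preserves the surface gravity and the angular velocity of the horizon. (The role of such modes for rotating black holes is discussed in \cite{DFMRS}.) We exclude them with the help of a theorem of Andersson, H\"afner and Whiting, \cite{AHW}. This gives the negative mode for every spin (Theorem \ref{modes}), together with the change of degree needed for bifurcation. A conservation law then turns solutions of a gauge fixed elliptic system into solutions of the field equations.

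\section{The Variational Problem}

Let $g$ be a Lorentzian metric on a four-manifold, with connection $D^g$, wave operator $\Box_g$ and Einstein tensor $G$. The curvature acts on symmetric tensors by $\Rm_g(h)_{ij}:=R_{ikjl}h^{kl}$, with the sign for which $\Rm_g(g)=\Ric$. The action of quadratic gravity is
$$I_{\alpha,\beta}[g]:=\int\left(R-\alpha\langle C,C\rangle+\beta R^2\right)dV_g\,,\qquad\alpha>0\,,\quad\beta\in{\bf R}\,,$$
and its Euler-Lagrange equation is (see \cite{LPPS})
\begin{equation}\label{EL}
G-4\alpha B+2\beta R\left(\Ric-\tfrac14Rg\right)+2\beta\left(g\,\Box_gR-D^gdR\right)=0\,.
\end{equation}
If $R\equiv0$, the Bianchi identities give $2B=\Box_g\Ric+2\Rm_g(\Ric)-\frac12\langle\Ric,\Ric\rangle g$. Hence, for any $\beta$, a scalar flat metric satisfies \eqref{EL} if and only if the tensor
\begin{equation}\label{E}
\EE_\lambda(g):=\left(\lambda-\Box_g\right)G-2\Rm_g(G)+\tfrac12\langle G,\Ric\rangle g
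\end{equation}
vanishes for $\lambda=1/(2\alpha)$. This tensor is the gradient of $\int(\langle\Ric,\Ric\rangle-\frac12R^2-\lambda R)\,dV_g$ (see Chapter 4 of \cite{Be}). By diffeomorphism invariance, and by taking the trace in \eqref{E}, every metric satisfies
\begin{equation}\label{Noether}
\dv_g\EE_\lambda(g)=0\,,\qquad\tr_g\EE_\lambda(g)=\left(\Box_g-\lambda\right)R\,.
\end{equation}
A rescaling $g\mapsto c^2g$ takes zeros of $\EE_\lambda$ to zeros of $\EE_{\lambda/c^2}$. We may therefore fix the size of the black hole and use $\lambda$ as a parameter.

For a one-form $\xi$, identified with its dual vector field, we put $\KK_g\xi:=\Lie_\xi g-(\dv_g\xi)g$, so that $\dv_g\KK_g\xi=\Box_g\xi+\Ric(\xi)$. At a Ricci flat metric, the \emph{Lichnerowicz operator} is $L:=-\Box-2\Rm$. Writing $\bar h:=h-\frac12(\tr h)g$, the linearized Ricci tensor is given by $2\Ric'(h)=Lh+\Lie_{\dv\bar h}\,g$, and
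\begin{equation}\label{comm}
\tr Lh=-\Box\tr h\,,\qquad\dv Lh=-\Box\dv h\,,\qquad L\KK\xi=-\KK\Box\xi\,.
\end{equation}

We work on $\MM:={\bf R}\times(0,\infty)\times{\bf S}^2$ with coordinates $(t,\rho,\theta,\phi)$. We set $s:=1+\cosh\rho$ and denote by $y\in{\bf R}^3$ the point with spherical coordinates $(s,\theta,\phi)$. A real tensor field on $\MM$ is \emph{admissible} if it is invariant under the flows of $\partial_t$ and $\partial_\phi$ and under the reflections $(t,\phi)\mapsto(-t,-\phi)$ and $\theta\mapsto\pi-\theta$. In particular, an admissible one-form is a combination of $d\rho$ and $d\theta$.

By a \emph{black hole} we mean a positive constant multiple of an admissible, real analytic, Lorentzian metric $g$ on $\MM$ such that:
\begin{enumerate}[(a)]
\item The level sets of $t$ are spacelike.
\item The metric extends analytically across a bifurcate Killing horizon at $\rho=0$, with spherical sections and surface gravity $\kappa>0$, generated by $\partial_t+\Omega\partial_\phi$ for a constant $\Omega$.
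\item In the coordinates $(t,y)$, the derivatives of order $j\geq0$ of $g-(-dt^2+dy^2)$ are $O(s^{-1-j})$.
\end{enumerate}
Mass and angular momentum are defined by the Komar integrals at infinity.

\section{Axially Symmetric Tensors on the Kerr Exterior}

We normalize the subextremal Kerr metrics by $M^2-a^2=1$. Then $a$ ranges over ${\bf R}$ and the spin $\chi=a/\sqrt{1+a^2}$ ranges over $(-1,1)$. With the Boyer-Lindquist radius written as $r=M+\cosh\rho$, the metric is
$$g_a=-N^2dt^2+\Sigma\left(d\rho^2+d\theta^2\right)+\frac{\Pi}{\Sigma}\sin^2\theta\left(d\phi-\omega\,dt\right)^2,$$
where
\begin{gather*}
\Sigma=r^2+a^2\cos^2\theta\,,\qquad\Pi=(r^2+a^2)^2-a^2\sinh^2\!\rho\,\sin^2\theta\,,\\
N^2=\Sigma\sinh^2\!\rho/\Pi\,,\qquad\omega=2Mar/\Pi\,.
\end{gather*}
Its horizon has $\kappa=1/([M+1]^2+a^2)$ and $\Omega=a\kappa$. From now on $D$, $\Box$, $\Rm$, $\KK$ and $L$, without a label, refer to $g_a$.

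We first move admissible tensors to a fixed Riemannian manifold, using the complex form of the Kerr metric (cf. \cite{BMY}, \cite{MPS}). Let $X:={\bf R}^2\times{\bf S}^2$, with polar coordinates $(\rho,\tau)$ on ${\bf R}^2$ and $(\theta,\psi)$ on ${\bf S}^2$. Since the components of an admissible tensor depend only on $(\rho,\theta)$, the substitution
\begin{equation}\label{wick}
\tau=i\kappa t\,,\qquad\psi=\phi-\Omega t
\end{equation}
turns it into a complex tensor on $X\setminus\{\rho=0\}$. This substitution is linear with constant coefficients, so it commutes with contractions, covariant derivatives and curvature. We have $g_a=\sum_j(e_a^j)^2$ for the coframe
\begin{gather*}
e^0_a=\kappa^{-1}N\,d\tau\,,\qquad e^1_a=\sqrt\Sigma\,d\rho\,,\qquad e^2_a=\sqrt\Sigma\,d\theta\,,\\
e^3_a=\sqrt{\Pi/\Sigma}\,\sin\theta\left(d\psi+i\kappa^{-1}[\omega-\Omega]\,d\tau\right).
\end{gather*}
For $a=0$ this is the Riemannian Schwarzschild metric $\gamma$ of mass one, which is analytic on $X$ and has bounded geometry. We write $\nabla$, $\Delta$ and $\lvert\,\cdot\,\rvert$ for its connection, rough Laplacian and Hermitian norm.

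Let $A_a$ be the bundle map sending $e^j_a$ to $e^j_0$, extended to all tensors. \emph{We identify each admissible tensor with its image under \eqref{wick} followed by $A_a$.} Then $g_a$ becomes $\gamma$, and $\lvert u\rvert$ is the Euclidean length of the components of $u$ in an orthonormal frame of $g_a$. The images are the tensors which are invariant under both rotations of $X$, under $(\tau,\psi)\mapsto(-\tau,-\psi)$ and under $\theta\mapsto\pi-\theta$, and which are sent to their conjugates by $\tau\mapsto-\tau$. This class does not depend on $a$.

\begin{lemma}\label{conn} The maps $A_a^{\pm1}$ extend analytically to $X$. On admissible tensors,
$$D=w^{-1/2}\nabla+\Gamma_a\,,\qquad w:=\Sigma/s^2\,,$$
where $\Gamma_a$ has order zero, is analytic on $X$ and depends smoothly on $a$. Moreover, $\nabla^j\Gamma_a=O(s^{-2-j})$ and $\nabla^j\Rm=O(s^{-3-j})$, locally uniformly in $a$.
\end{lemma}
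\noindent{\it Proof.\:} Put $f_1:=s^2/(4\kappa\sqrt\Pi)$ and $f_2:=\sqrt\Pi/\Sigma$. On one-forms,
\begin{gather*}
A_a^{-1}=w^{1/2}\left(\Id+\eta_1\otimes\partial_\tau+\eta_2\otimes\partial_\psi\right),\\
\eta_1=(f_1-1)\,d\tau\,,\qquad\eta_2=(f_2-1)\,d\psi+i\kappa^{-1}f_2(\omega-\Omega)\,d\tau\,.
\end{gather*}
The coefficients are analytic in $\rho^2$ and $\cos\theta$. The functions $f_1-1$ and $\omega-\Omega$ vanish at $\rho=0$, and $f_2-1$ vanishes at $\cos\theta=\pm1$. Since $\rho^2d\tau$ and $\sin^2\theta\,d\psi$ are analytic on $X$, so are $\eta_1$ and $\eta_2$. The map in parentheses has determinant $f_1f_2>0$, and its inverse has the same form with other analytic one-forms.

Consequently, the first order part of $D-w^{-1/2}\nabla$ only differentiates along $\partial_\tau$ and $\partial_\psi$. If $\Lie_Zu=0$, then $\nabla_Zu$ is an algebraic expression in $\nabla Z$ and $u$. This defines $\Gamma_a$.

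For large $s$ we repeat the computation in the Lorentzian coordinates $(t,y)$ of the two metrics. There the same change of coframe is
$$w^{1/2}\left(\Id+\left[s^2\Pi^{-1/2}-1\right]dt\otimes\partial_t+\left[(f_2-1)\,d\phi-f_2\,\omega\,dt\right]\otimes\partial_\phi\right).$$
The two one-forms are smooth in $y$ and have sizes $O(s^{-1})$ and $O(s^{-3})$, while $w=1+O(s^{-1})$. Each derivative gains a power of $s$. The Christoffel symbols of both metrics are $O(s^{-2})$, and the estimates follow. {\bf q.e.d.}
\\

\begin{lemma}\label{ext} Let $U:=-\rho e^{-\kappa t}$ and $V:=\rho e^{\kappa t}$. An admissible tensor which is analytic on $X$ extends analytically, in the coordinates $(U,V,\theta,\psi)$, to a neighborhood of $\{UV=0\}$.
\end{lemma}
\noindent{\it Proof.\:} Undo $A_a$. Near $\rho=0$ the components are convergent power series in $z=\rho e^{i\tau}$ and $\bar z$. Substituting $z=-U$ and $\bar z=V$, we get an analytic tensor near the sphere $U=V=0$. By invariance and \eqref{wick}, it agrees with the given one for $U<0<V$, so it is real. The flow of $\partial_t+\Omega\partial_\phi=\kappa(V\partial_V-U\partial_U)$ extends it along $\{UV=0\}$. {\bf q.e.d.}

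\subsection{The Fredholm Property}

All spaces below are real spaces of admissible tensors on $X$ of a fixed type, and $H^k$ is the usual Sobolev space of $\gamma$. Let $\HH$ be the completion of the smooth, compactly supported tensors in the norm $\lVert\nabla u\rVert_{L^2}$, and let $\HH^*$ be its dual. On radial functions $\Delta=s^{-2}\partial_s\,s(s-2)\partial_s$, so $-\Delta s^{-1/2}\geq\frac14s^{-5/2}$ and $-\Delta s^{-1}=2s^{-4}$. These positive supersolutions give the Hardy inequalities
\begin{equation}\label{hardy}
\int_X\frac{\lvert u\rvert^2}{4s^2}\leq\int_X\lvert\nabla_1u\rvert^2\,,\qquad\int_X\frac{2\lvert u\rvert^2}{s^3}\leq\int_X\lvert\nabla_1u\rvert^2\,,
\end{equation}
where $\nabla_1$ is the derivative in the unit radial direction. For large $s$ our tensors are functions of $y\in{\bf R}^3$, so elements of $\HH$ are in $L^6$ there. Hence $\HH^*$ contains, with continuous inclusions,
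\begin{equation}\label{dual}
L^1\cap L^2\,,\qquad s^{-1}L^2\,,\qquad\text{first derivatives of tensors in }L^2\,.
\end{equation}
We define
$$\XX^k:=\{u\in\HH\,\lvert\,\nabla u\in H^{k-1}\}\,,\qquad\YY^k:=H^k\cap\HH^*\,.$$
For $k\geq3$, elements of $\XX^k$ are bounded and tend to zero at infinity.

For $\lambda\geq0$, let $P_{a,\lambda}:=-\Delta+\lambda w$. The Riesz Theorem gives an inverse $P_{a,\lambda}^{-1}:\HH^*\rightarrow\HH$ of norm at most one, with values in $H^1$ if $\lambda>0$. By elliptic estimates on unit balls, applied to $\nabla u$, the operator $P_{a,\lambda}$ is an isomorphism
\begin{equation}\label{spaces}
\XX^{k+2}\rightarrow\YY^k\quad\text{if }\lambda=0\,,\qquad\YY^{k+2}\rightarrow\YY^k\quad\text{if }\lambda>0\,.
\end{equation}
In the second case, the solution lies in $\HH^*$ because $\lambda wu=P_{a,\lambda}u+\Delta u$, and multiplication by $w^{\pm1}$ is bounded on $\HH$ by \eqref{hardy}.

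From Lemma \ref{conn} we obtain
\begin{equation}\label{split}
w\left(L+\lambda\right)=P_{a,\lambda}+W_a\,,\qquad W_a=O(s^{-2})\nabla+O(s^{-3})\,,
\end{equation}
and a formula of the same kind for $w(\lambda-\Box)$. By \eqref{hardy} and \eqref{dual}, $W_a$ maps $\XX^{k+1}$ to $\YY^k$, and its part supported in $\{s\geq s_0\}$ has norm $O(1/s_0)$. Rellich's Theorem then shows that $W_a$ is compact from $\XX^{k+2}$ to $\YY^k$ and from $\HH$ to $\HH^*$. It is also norm continuous in $a$. Thus $L+\lambda$ and $\lambda-\Box$ are Fredholm operators of index zero between the spaces \eqref{spaces}, with kernels independent of $k$.

On one-forms we can say more, because regularity at the axis forces a conserved flux to vanish.

\begin{lemma}\label{flux} Let $\xi$ be a smooth admissible one-form on $\MM$ with $\dv\xi=0$ and $\Box\xi=0$. Then $d\xi=0$. If, in addition, $\lvert\xi\rvert$ is bounded near $\rho=0$ and is $o(s)$ at infinity, then $\xi=0$.
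\end{lemma}
\noindent{\it Proof.\:} Write $d\xi=b\,e_a^1\wedge e_a^2$. Since $g_a$ is Ricci flat, the hypotheses give $\dv d\xi=0$, which says that $b\sinh\rho\sin\theta$ is constant. Letting $\theta\to0$, we get $b=0$. Thus $\xi=du$ for an admissible function $u$, and
$$0=\Sigma\,\Box u=\frac{1}{\sinh\rho}\,\partial_\rho\left(\sinh\rho\,\partial_\rho u\right)+\Delta_{{\bf S}^2}u\,.$$
Expand $u$ in the Legendre polynomials $P_\ell(\cos\theta)$. Only even $\ell$ occur. Since $u$ is bounded near $\rho=0$, the $\ell$-th coefficient is a multiple of $P_\ell(\cosh\rho)$, which grows like $s^\ell$. As $u=o(s^2)$, it is constant. {\bf q.e.d.}
\\

\begin{prop}\label{forms} On functions and one-forms, $\lambda-\Box$ is an isomorphism between the spaces \eqref{spaces} for every $\lambda\geq0$. For $\lambda>0$ it is also injective on $H^1$.
\end{prop}
\noindent{\it Proof.\:} It suffices to prove injectivity. The complex metric $g_a$ is smooth on $X$, and its volume form is a positive constant times $w\,dV_\gamma$. If $(\lambda-\Box)\xi=0$ for a one-form $\xi$, integration by parts against compactly supported approximations of $\xi$ gives
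$$\int_X\left(\lvert d\xi\rvert^2+(\dv\xi)^2+\lambda\lvert\xi\rvert^2\right)w\,dV_\gamma=0\,.$$
All terms are nonnegative because $\xi$ and $d\xi$ involve only $e_a^1$ and $e_a^2$, with real coefficients. So $\xi=0$, directly if $\lambda>0$ and by Lemma \ref{flux} if $\lambda=0$. For a function $u$ the integrand is $\lvert du\rvert^2+\lambda u^2$, and the conclusion is immediate. {\bf q.e.d.}

\section{Negative Modes of the Lichnerowicz Operator}

For $a=0$ the operator $L$ is symmetric, and it is described by the following lemma, which is proved in Appendix A. The negative direction corresponds to the mode of \cite{GPY}.

\begin{lemma}\label{schw} On symmetric two-tensors in $\HH$, the quadratic form
$$Q(h):=\int_X\left(\lvert\nabla h\rvert^2-2\langle\Rm_\gamma(h),h\rangle\right)dV_\gamma\,,$$
where the product is Hermitian, has Morse index one and trivial kernel.
\end{lemma}

For $a\neq0$ we use the following special case of Theorem 6.1 of \cite{AHW} (frequency zero and weight $-1$). It is a linear uniqueness theorem of the kind first obtained by Carter, \cite{Ca}.

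\begin{theorem*}[Andersson, H\"afner, Whiting] Let $h$ be a stationary solution of $\Ric'(h)=0$ and $\dv\bar h=0$ on a Kerr spacetime with $0<\lvert a\rvert<M$. Assume that $h$ is a smooth solution across the future horizon and that its Cartesian components satisfy $s^{j-1}\partial^jh\in L^2(dy)$ near infinity for all $j\geq0$. Then $h$ is the sum of a linearized Kerr metric and the Lie derivative of the metric along a smooth stationary vector field.
\end{theorem*}

Regularity on $X$ is stronger than regularity at the future horizon, and it removes the linearized Kerr metrics.

\begin{prop}\label{nondeg} For every $a\in{\bf R}$, the only symmetric tensor $h\in\HH$ with $Lh=0$ is $h=0$. Consequently, $L:\XX^{k+2}\rightarrow\YY^k$ is an isomorphism.
\end{prop}
\noindent{\it Proof.\:} By Lemma \ref{schw} we may assume $a\neq0$. By \eqref{split}, $h$ belongs to every $\XX^k$ and is analytic on $X$. From \eqref{comm} and Proposition \ref{forms} we get $\tr h=0$ and $\dv h=0$, so $\Ric'(h)=0$. Since $h/s\in L^2$, elliptic estimates on rescaled dyadic annuli give $s^{j-1}\partial^jh\in L^2$ for all $j$. In particular, $h=O(s^{-1/2})$. By Lemma \ref{ext}, $h$ extends across the horizon as a solution. It can be continued through the globally hyperbolic region between the two horizons by solving $Lh=0$, which preserves stationarity and the gauge conditions. Therefore the theorem above applies.

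A variation of the direction of the axis is a Lie derivative along a stationary field, and so is the effect of passing to Boyer-Lindquist coordinates. Thus, on $\MM$,
$$h=\dot g+\Lie_Yg_a\,,$$
where $\dot g$ is the derivative of the Kerr family in a direction $(\dot M,\dot a)$ at fixed $(t,r,\theta,\phi)$, and $Y$ is stationary. After taking real parts and averaging over the axial rotations and the two reflections, $Y$ is admissible.

We claim that $\dot M=\dot a=0$. For parameters $(M',a')$ near $(M,a)$, put $c:=(M'^2-a'^2)^{1/2}$ and $r=M'+c\cosh\rho$, and apply \eqref{wick} with the corresponding constants
\begin{equation}\label{kO}
\kappa'=\kappa(a'/c)/c\,,\qquad\Omega'/\kappa'=a'/c\,.
\end{equation}
The Kerr metric becomes $c^2g_{a'/c}$. By Lemma \ref{conn} these metrics form a smooth family of smooth tensors on $X$ (in this step we do not apply $A_a$). Their derivative $k$ at fixed $(\tau,\rho,\theta,\psi)$ is therefore smooth on $X$. The chain rule gives
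$$k-h=\Lie_\Xi\,g_a\,,\qquad\Xi:=(\dot M+\dot c\cosh\rho)\,\partial_r-Y+tZ\,,$$
where $Z$ is the Killing field
$$Z:=-(\dot\kappa/\kappa)\,\partial_t+\kappa\,(\Omega/\kappa)^{\textstyle\cdot}\,\partial_\phi\,.$$
Since $t=-i\tau/\kappa$, the field $\Xi$ is multivalued on $X\setminus\{\rho=0\}$. It changes by $-2\pi iZ/\kappa$ after one turn in $\tau$.

By the usual prolongation of the Killing equation, $DD\Xi$ is a linear combination of $D(k-h)$ and of contractions of the curvature with $\Xi$. So, along any curve, the pair $(\Xi,D\Xi)$ solves a linear differential equation whose coefficients and source are smooth on $X$. Integrating radially from $\rho=1$, we find that this pair is bounded for $0<\rho\leq1$ and $0\leq\tau\leq2\pi$. Its change around a circle of radius $\rho$ is then $O(\rho)$. Hence $Z$ and $DZ$ vanish at $\rho=0$. As $Z$ is a constant combination of $\partial_\tau$ and $\partial_\psi$, this forces $Z=0$. By \eqref{kO}, the derivatives of $a'/c$ and $c$ vanish, which proves the claim.

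Now $h=\Lie_Yg_a$, and $Y=-\Xi$ is bounded near $\rho=0$. The conditions $\tr h=0$ and $\dv h=0$ say that the one-form $\xi$ dual to $Y$ satisfies $\dv\xi=0$ and $\Box\xi=0$. By Lemma \ref{flux} it is closed, so $D\xi=h/2=O(s^{-1/2})$. Since $\Gamma_a=O(s^{-2})$, radial integration gives $\xi=O(s^{1/2})$. The second part of Lemma \ref{flux} shows that $\xi=0$. {\bf q.e.d.}
\\

We next count the negative eigenvalues modulo two. By \eqref{split}, the operator $T_{a,\lambda}:=P_{a,\lambda}^{-1}W_a$ is compact on $\HH$. When $\Id+T_{a,\lambda}$ is invertible, its Leray-Schauder index is $\ind(a,\lambda):=(-1)^n$, where $n$ is the total algebraic multiplicity of the eigenvalues of $T_{a,\lambda}$ in $(-\infty,-1)$. This index is constant along norm continuous paths of invertible operators.

For $\lambda>0$, $T_{a,\lambda}$ maps $\XX^k$ into $\YY^{k+1}$. So the generalized eigenspaces of its nonzero eigenvalues lie in every $\YY^k$, and the index may be computed in any of these spaces. We denote by $\sigma_a$ the set of $\lambda>0$ for which $\Id+T_{a,\lambda}$, or equivalently $L+\lambda$, is not invertible.

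\begin{theorem}\label{modes} For every $a\in{\bf R}$, the set $\sigma_a$ is finite and contains a point $\lambda_a$ at which $\ind(a,\cdot)$ changes sign. In particular, every subextremal Kerr metric carries an admissible tensor $h\neq0$ such that
$$Lh=-\lambda_ah\,,\qquad\tr h=0\,,\qquad\dv h=0\,.$$
This tensor is analytic across the horizon and decays exponentially.
\end{theorem}
\noindent{\it Proof.\:} The operators $P_{a,\lambda}^{-1}:\HH^*\rightarrow\HH$ are uniformly bounded. For $\lambda>0$ they are norm continuous in $(a,\lambda)$ and analytic in $\lambda$, because $P_{a,\lambda}:H^1\rightarrow H^{-1}$ is invertible. To treat the endpoints, consider the tensors $v=-\Delta u$ with $u$ smooth and compactly supported, which are dense in $\HH^*$. They satisfy
$$P_{a,\lambda}^{-1}v-u=-\lambda P_{a,\lambda}^{-1}(wu)\,,\qquad\lVert P_{a,\lambda}^{-1}v\rVert_\HH^2\leq\frac{\lVert v\rVert_{L^2}^2}{\lambda\inf w}\,.$$
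Hence $P_{a,\lambda}^{-1}$ is strongly continuous at $\lambda=0$ and tends strongly to zero as $\lambda\to\infty$. Since $W_a$ is compact and norm continuous, $T_{a,\lambda}$ is norm continuous on ${\bf R}\times[0,\infty)$, and it tends to zero in norm as $\lambda\to\infty$. Thus $\ind(a,\lambda)=1$ for large $\lambda$.

The operator $\Id+T_{0,0}$ is the self-adjoint operator representing $Q$ on $\HH$, so $\ind(0,0)=-1$ by Lemma \ref{schw}. By Proposition \ref{nondeg}, $\Id+T_{a,0}$ is invertible for all $a$. Therefore $\ind(a,0)=-1$, and $\ind(a,\lambda)=-1$ for small $\lambda$. It follows that $\sigma_a$ lies in a compact subset of $(0,\infty)$. It is finite by the Analytic Fredholm Theorem, and the index changes at one of its points.

An element of the kernel of $L+\lambda_a$ is trace free and divergence free by \eqref{comm} and Proposition \ref{forms}. It is analytic on $X$, so Lemma \ref{ext} applies. Its decay follows from the first step of Appendix B. {\bf q.e.d.}
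\\

\begin{remark}\normalfont The tensor $h\cos(\sqrt{\lambda_a}\,x)$ solves the linearized vacuum equations on the five-dimensional string $g_a+dx^2$. So the stationary Gregory-Laflamme mode computed in \cite{MPS} exists for every subextremal spin.
\end{remark}

\section{Non-Kerr Black Holes}

We now fix $a$ and look for zeros of $\EE_\lambda$ of the form $g=g_a+h$, with $h$ small in $\XX^8$. We use the gauge one-form of DeTurck (\cite{DT}; see \cite{AKW} for its use with stationary black holes),
$$\xi(h)_j:=g^{kl}\left(D_kh_{lj}-\tfrac12D_jh_{kl}\right),$$
for which
\begin{equation}\label{DT}
2\Ric(g)-\Lie_{\xi(h)}g=-g^{kl}D_kD_lh+O\left(\lvert Dh\rvert^2+\lvert\Rm\rvert\,\lvert h\rvert\right).
\end{equation}
Our gauge fixed equation is $F(h,\lambda)=0$, where
$$F(h,\lambda):=2\EE_\lambda(g)-\KK_g\left[(\lambda-\Box)\,\xi(h)\right].$$
Clearly, $F(0,\lambda)=0$. Since $g_a$ is Ricci flat, the linearization of $2\EE_\lambda$ is $(L+\lambda)(L\bar h+\KK\dv\bar h)$. By \eqref{comm} the gauge terms cancel, leaving
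\begin{equation}\label{lin}
\partial_hF(0,\lambda)\,h=(L+\lambda)L\bar h\,.
\end{equation}

The next lemma shows that these expressions act on our spaces.

\begin{lemma}\label{analytic} Let $k\geq3$ and $d\geq2$. Consider a finite sum of contractions of products $c(u)\otimes u_1\otimes\cdots\otimes u_m$ with $m\geq1$. Here $c(u)$ is a convergent power series in $u$, formed with $g_a$, and each $u_i$ is either $D^j\Rm$ with $j\geq0$, or $D^ju$ with $1\leq j\leq d$. If no term has the form $c(u)\otimes Du$, then the sum is an analytic map from a neighborhood of zero in $\XX^{k+d}$ to $\YY^k$.
\end{lemma}
\noindent{\it Proof.\:} Each $u_i$ lies in the algebra $H^k$. Bounded tensors with derivative in $H^k$ form a Banach algebra of multipliers of $H^k$, in which $c(u)$ converges. So each term is analytic with values in $H^k$. To obtain values in $\HH^*$ we use \eqref{dual}. Terms with $m\geq2$ lie in $L^1\cap L^2$, and $c(u)D^j\Rm$ lies in $s^{-1}L^2$. Finally, for $j\geq2$,
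$$c(u)D^ju=D\left(c(u)D^{j-1}u\right)-c'(u)\,Du\,D^{j-1}u\,,$$
where the first term is the derivative of an $L^2$ tensor and the second has $m=2$. {\bf q.e.d.}
\\

If $\Rm$ counts as two derivatives, every term of $F$ contains two or four derivatives. Hence $F$ is analytic from a neighborhood of $\{0\}\times(0,\infty)$ in $\XX^8\times{\bf R}$ to $\YY^4$. Similarly, $\Ric(g)$ and the expression \eqref{DT} are analytic with values in $\YY^6$. Applying the lemma to pairs $u=(h,\zeta)$, we also see that $\Box_g$ and multiplication by the curvature of $g$ depend continuously on $h$, as operators from $\XX^5$ to $\YY^3$.

\begin{prop}\label{gauge} Let $\lambda_*>0$, and let $(h,\lambda)$ be a zero of $F$ sufficiently close to $(0,\lambda_*)$. Then $g=g_a+h$ is a black hole with the same $\kappa$ and $\Omega$ as $g_a$, and
$$\EE_\lambda(g)=0\,,\qquad R(g)=0\,,\qquad\xi(h)=0\,.$$
Moreover, $\Ric(g)\equiv0$ only if $h=0$.
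\end{prop}
\noindent{\it Proof.\:} Put $\zeta:=(\lambda-\Box)\xi(h)$, which lies in $H^5\subset\XX^5$. Taking the divergence of $F=0$ and using \eqref{Noether}, we get
$$\Box_g\zeta+\Ric(\zeta)=0\,.$$
This operator is close to $\Box:\XX^5\rightarrow\YY^3$, which is invertible by Proposition \ref{forms}. Hence $\zeta=0$ and $\EE_\lambda(g)=0$. The same proposition gives $\xi(h)=0$. By \eqref{Noether}, $(\lambda-\Box_g)R=0$. Since $\lambda-\Box_g:\YY^5\rightarrow\YY^3$ is close to the invertible operator $\lambda_*-\Box$, we obtain $R=0$.

The left hand side of \eqref{DT} has derivative $L$ at $h=0$. By Proposition \ref{nondeg} and the Inverse Function Theorem, its only small zero is $h=0$. This proves the last statement.

It remains to check that $g$ is a black hole. Replacing $D$ by $w^{-1/2}\nabla+\Gamma_a$, the equation $F=0$ becomes a quasilinear system of order four on $X$ with analytic coefficients. By the computation leading to \eqref{lin}, its symbol at $h=0$ and a covector $\eta$ is $k\mapsto w^{-2}\lvert\eta\rvert^4\bar k$. So the system is uniformly elliptic for small $h$. Therefore $h$ has bounded derivatives of all orders, and it is analytic by \cite{Mo}.

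As $\lvert h\rvert$ is uniformly small, $g$ is Lorentzian on $\MM$ and satisfies (a). By Lemma \ref{ext} it extends analytically near $\{UV=0\}$. The extension is nondegenerate, because $\gamma+h$ is nondegenerate at $\rho=0$. The Killing field $\kappa(V\partial_V-U\partial_U)$ vanishes on the spacelike sphere $U=V=0$, so it generates a bifurcate horizon of surface gravity $\kappa$. This is (b). Condition (c) is proved in Appendix B. {\bf q.e.d.}
\\

We can now prove the main result. The degree argument is that of Krasnosel'skii, \cite{Kr}.

\begin{theorem}\label{main} Let $\alpha>0$, $\beta\in{\bf R}$ and $\chi\in(-1,1)$, and put $a:=\chi/\sqrt{1-\chi^2}$. There is a family of black holes
$$g^\epsilon=c_\epsilon^2\left(g_a+h_\epsilon\right),\qquad0\leq\epsilon<\epsilon_0\,,$$
solving the field equations \eqref{EL}, with $c_\epsilon>0$ and $h_\epsilon\in\XX^8$ analytic in $\epsilon$, such that:
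\begin{enumerate}[(i)]
\item The metric $g^0$ is the Kerr metric of spin $\chi$ and mass $\sqrt{2\alpha\lambda_a(1+a^2)}$.
\item For $\epsilon>0$, the metric $g^\epsilon$ is scalar flat but not Ricci flat. Its Ricci tensor decays exponentially.
\item The horizon of $g^\epsilon$ satisfies $\Omega/\kappa=a$.
\item The mass and angular momentum of $g^\epsilon$ tend to those of $g^0$ as $\epsilon\to0$.
\end{enumerate}
\end{theorem}
\noindent{\it Proof.\:} For $v\in\YY^6$, let $h_v\in\XX^8$ be the solution of $L\bar h_v=v$ given by Proposition \ref{nondeg}, and define
$$\Psi(v,\lambda):=P_{a,\lambda}^{-1}\left[wF(h_v,\lambda)\right]\in\YY^6\,.$$
This map is analytic near $(0,\lambda_a)$ and vanishes for $v=0$. By \eqref{lin} and \eqref{split},
$$\partial_v\Psi(0,\lambda)=\Id+T_{a,\lambda}\,.$$

Write $\YY^6=E\oplus E'$, where $E$ is the finite dimensional generalized kernel of $\Id+T_{a,\lambda_a}$ and $E'$ is its invariant complement. We solve the $E'$ component of $\Psi=0$ by the analytic Implicit Function Theorem. What remains is an analytic equation $b(e,\lambda)=0$, with $e$ and $b$ in $E$ and $b(0,\lambda)=0$.

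The matrix $\partial_eb(0,\lambda)$ is the Schur complement of the $E'$ block of $\Id+T_{a,\lambda}$. That block is invertible near $\lambda_a$, so its index is constant. Hence, for $\lambda\neq\lambda_a$ close to $\lambda_a$, the sign of $\det\partial_eb(0,\lambda)$ is a fixed multiple of $\ind(a,\lambda)$. By Theorem \ref{modes}, it changes at $\lambda_a$.

Suppose that $b$ had no zeros with $e\neq0$ near $(0,\lambda_a)$. Then the Brouwer degree of $b(\cdot,\lambda)$ on a small ball would be independent of $\lambda$ and equal to this sign, a contradiction. So $(0,\lambda_a)$ lies in the closure of the semianalytic set $\{b=0,\ e\neq0\}$. The Curve Selection Lemma (\cite{Lo}) gives an analytic curve starting at $(0,\lambda_a)$ and lying in this set for $\epsilon>0$.

We obtain an analytic curve $(h_\epsilon,\lambda(\epsilon))$ of zeros of $F$, with $h_0=0$ and $h_\epsilon\neq0$ for $\epsilon>0$. Put $c_\epsilon^2:=2\alpha\lambda(\epsilon)$. By Proposition \ref{gauge}, $g^\epsilon$ is a scalar flat black hole with $\EE_{1/(2\alpha)}(g^\epsilon)=0$, so it solves \eqref{EL}, and it is not Ricci flat for $\epsilon>0$. The ratio $\Omega/\kappa$ is invariant under rescaling. The decay in (ii) and the limits in (iv) are proved in Appendix B. {\bf q.e.d.}
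\\

By (iv), for small $\epsilon$ the mass and angular momentum of $g^\epsilon$ are those of a subextremal Kerr metric, which also solves \eqref{EL}. This gives the following consequence.

\begin{cor} For every $\alpha>0$ and $\beta\in{\bf R}$, there are pairs of non isometric black holes solving \eqref{EL} with the same mass $M$ and the same angular momentum $J\neq0$. The values of $J/M^2$ for which this happens are dense in $(-1,1)$.
\end{cor}

\begin{remark}\normalfont For each spin, branching of this kind occurs at only finitely many masses. Indeed, if $g=g_a+h$ is a scalar flat zero of $\EE_\lambda$, then \eqref{E} is a linear equation for $\Ric(g)$ whose operator is close to $L+\lambda$. So $\Ric(g)=0$ when $(h,\lambda)$ is near a point $(0,\lambda_*)$ with $0<\lambda_*\notin\sigma_a$. By Lemma \ref{schw}, $\sigma_0$ is a single point. We do not prove this for $a\neq0$, nor do we address the stability or the global continuation of the branches.
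\end{remark}

\section*{Appendix A. The Index of the Schwarzschild Metric}

In this appendix we prove Lemma \ref{schw}. We show that $Q$ is positive on the nonzero elements of a hyperplane of $\HH$ and that it takes a negative value. The inequalities are derived for smooth, compactly supported tensors and extend to $\HH$ by density.

Put $x:=2/s\in(0,1]$, $f:=1-x$ and $e^j:=e^j_0$. The curvature operator of $\gamma$ is diagonal in this frame. The sectional curvature is $x/s^2$ on the planes $01$ and $23$, and $-x/(2s^2)$ on the other four coordinate planes. The trace part of $h$ splits off, and $Q$ is positive on it. A trace free admissible tensor has components
\begin{gather*}
h_{00}=\frac p2+\frac q{\sqrt2}\,,\qquad h_{11}=\frac p2-\frac q{\sqrt2}\,,\qquad h_{12}=\frac u{\sqrt2}\,,\\
h_{22}=-\frac p2+\frac v{\sqrt2}\,,\qquad h_{33}=-\frac p2-\frac v{\sqrt2}\,,\qquad h_{03}=\frac{im}{\sqrt2}\,,
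\end{gather*}
with $p,q,u,v,m$ real. Then $\lvert h\rvert^2=p^2+q^2+u^2+v^2+m^2$ and
\begin{equation}\label{pot}
-2s^2\langle\Rm_\gamma(h),h\rangle=x\left(-4p^2+2q^2-u^2+2v^2-m^2\right).
\end{equation}
The imaginary part, given by $m$, also splits off. Its potential is absorbed by the second inequality in \eqref{hardy}, whose weight is $x/s^2$. Since $\nabla_0h\neq0$ wherever $m\neq0$ and $\rho>0$, the form $Q$ is positive on this part. From now on $m=0$.

In the dual frame, $s\nabla_2e_1=\sqrt f\,e_2$, $s\nabla_3e_1=\sqrt f\,e_3$ and $s\nabla_3e_2=\cot\theta\,e_3$. With $n:=\sqrt2\,p-q$, this gives
\begin{align*}
s^2\left(\lvert\nabla_2h\rvert^2+\lvert\nabla_3h\rvert^2\right)={}&p_\theta^2+q_\theta^2+v_\theta^2-2\sqrt f\,u\,(n-v)_\theta+4fu^2\\
&+\left(u_\theta+\sqrt f\,[n-v]\right)^2+\left(u\cot\theta+\sqrt f\,[n+v]\right)^2\\
&+\left(2v\cot\theta+\sqrt f\,u\right)^2.
\end{align*}
After integration by parts on ${\bf S}^2$, the terms linear in $\sqrt f$ add up to $4\sqrt f\,u\,(v_\theta+2v\cot\theta-n_\theta)$.

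The decomposition into tensor spherical harmonics is orthogonal for $Q$ and for the norm of $\HH$. By the equatorial symmetry, only even degrees $\ell$ occur. Let $Y$ be the normalized zonal harmonic of degree $\ell$ and let $\Lambda:=\ell(\ell+1)$. In degree $\ell\geq2$, the functions $p$ and $q$ are radial multiples of $Y$, while $u$ and $v$ are radial multiples of
$$\frac{Y_\theta}{\sqrt\Lambda}\qquad\text{and}\qquad\frac{Y_{\theta\theta}-Y_\theta\cot\theta}{\sqrt{\Lambda(\Lambda-2)}}\,,$$
respectively. Using the same letters for the radial coefficients, the integral over ${\bf S}^2$ of the expression above is
\begin{multline}\label{ang}
\Lambda(p^2+q^2)+2fn^2+(\Lambda-1+5f)u^2+(\Lambda-4+2f)v^2\\-4\sqrt f\,u\left(\sqrt\Lambda\,n+\sqrt{\Lambda-2}\,v\right).
\end{multline}

Assume first that $\ell\geq2$, so that $\Lambda\geq6$. We discard $\lvert\nabla_0h\rvert^2$, and we add \eqref{pot}, \eqref{ang} and the term $x\lvert h\rvert^2$ supplied by \eqref{hardy}. The coefficients of $p^2$ and $q^2$ are at least $\Lambda-3x>0$, and $n^2\leq3(p^2+q^2)$. So the sum is at least
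\begin{multline*}
\tfrac13(\Lambda-3+9f)\,n^2+(\Lambda-1+5f)\,u^2+(\Lambda-2)\,v^2\\-4\sqrt f\,u\left(\sqrt\Lambda\,n+\sqrt{\Lambda-2}\,v\right).
\end{multline*}
After completing the squares in $n$ and $v$, the coefficient of $u^2$ is
$$\Lambda-1+f-\frac{12\Lambda f}{\Lambda-3+9f}=\frac{\Lambda(\Lambda-4-2f)-x(9f-3)}{\Lambda-3+9f}\geq\frac{6x}{\Lambda-3+9f}>0\,.$$
Thus the sum can vanish only if $n=u=v=0$, and then only if $p=q=0$. Hence $Q$ is positive in these degrees.

For $\ell=0$ we have $u=v=0$. Taking $x$ as the radial variable, and up to a positive constant factor,
\begin{equation}\label{l0}
Q(h)\geq\int_0^1\left(f\left[p_x^2+q_x^2\right]+\frac{-4xp^2+2xq^2+2fn^2}{x^2}\right)dx\,.
\end{equation}
Equality holds if $q=0$, because then $\nabla_0h=0$. The operator $p\mapsto-x(fp_x)_x$ is symmetric in $L^2(dx/x)$ on the polynomials vanishing at $x=0$, and it sends $x^j$ to $j^2x^j-j(j-1)x^{j-1}$. Its eigenvalues there are $1,4,9,\dots$, and the first eigenfunction is $x$. By polynomial approximation,
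$$\int_0^1fp_x^2\,dx\geq4\int_0^1\frac{p^2}{x}\,dx-6\left(\int_0^1p\,dx\right)^2.$$
So, on the hyperplane $\int_0^1p\,dx=0$, the right hand side of \eqref{l0} is positive unless $q=n=0$, that is, unless $h=0$.

Finally, $p=x^2$ and $q=0$ define a smooth tensor in $\HH$, for which \eqref{l0} equals
$$\int_0^1\left(8x^2-12x^3\right)dx=-\frac13\,.$$
This proves Lemma \ref{schw}.

\section*{Appendix B. Behavior at Infinity}

Let $g=g_a+h$ be as in Proposition \ref{gauge}. We work on $\{s\geq s_0\}$, with $s_0$ large, and regard the components in the coordinates $(t,y)$ as functions of $y$. Norms are Euclidean and $i,j$ are spatial indices. The operator $\mathcal{P}:=g^{ij}\partial_i\partial_j$ is uniformly close to the flat Laplacian, and $h$, $\partial h$ and $\partial^2h$ are small and tend to zero. The constants below are uniform for $(h,\lambda)$ near $(0,\lambda_*)$.

We first consider $S:=\Ric(g)$. By \eqref{E},
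$$\lvert\mathcal{P}S-\lambda S\rvert\leq\delta\left(\lvert S\rvert+\lvert\partial S\rvert\right),$$
where $\delta$ is as small as we wish if $s_0$ is large and $h$ is small. Hence $\mathcal{P}\lvert S\rvert^2\geq\lambda\lvert S\rvert^2$. Since $S\to0$, the maximum principle gives $\lvert S\rvert\leq Ce^{-cs}$ for some $c>0$. Interior estimates on unit balls give the same decay for all derivatives of $S$.

Next, \eqref{DT} with $\xi(h)=0$ gives $\lvert\mathcal{P}h\rvert\leq C(\lvert\partial h\rvert^2+s^{-3})$. As $h$ is small, it follows that $\mathcal{P}\lvert h\rvert^2\geq\lvert\partial h\rvert^2-s^{-3}$. For a large constant $C_1$, each function $u:=\pm h_{\mu\nu}+C_1\lvert h\rvert^2$ therefore satisfies $\mathcal{P}u\geq-C_2s^{-3}$. On the other hand, $\mathcal{P}s^{-3/4}\leq-\frac1{10}s^{-11/4}$. By the maximum principle, $h=O(s^{-3/4})$.

We now rescale balls of radius $s/2$ to unit size and apply the interior $W^{2,p}$ estimate to \eqref{DT}. The quadratic term is absorbed by means of the interpolation inequality $\lVert\partial h\rVert_{L^{2p}}^2\leq C\lVert h\rVert_{L^\infty}\lVert h\rVert_{W^{2,p}}$. Together with the Schauder estimates, this yields $\partial^jh=O(s^{-3/4-j})$ for all $j$. Returning to \eqref{DT}, the flat Laplacian of $h$ is $O(s^{-7/2})$, with the corresponding bounds for its derivatives. The Newtonian potential of such a source is $O(s^{-1})$. Hence $\partial^jh=O(s^{-1-j})$, which is condition (c).

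Finally, by Stokes' Theorem, each Komar integral at infinity is the sum of the Komar integral over $\{s=s_0\}$ and an integral over $\{s\geq s_0\}$ of $S$ contracted with the Killing field. The exponential bound on $S$ is uniform. By dominated convergence, the mass and angular momentum of $g$ tend to those of $g_a$ as $h\to0$.

\end{document}
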